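# Linear extension operators for second-order Sobolev spaces on unstructured sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper constructs a bounded linear extension operator for the trace of $L^{2,p}(\mathbb R^n)$ on an arbitrary set whenever $\max\{1,n/2\}<p<\infty$. Its norm is bounded in terms of $n$ and $p$ only. Such operators were known for $p>n$ and, by orthogonal projection, for $p=2$. In particular, the planar problem is settled in the range $1<p<2$. The main ingredient is an auxiliary problem in mixed form, in which the gradient is replaced by an independent vector field. That field need not approximate the gradient of the optimal extension, but its energy has the right size. The auxiliary problem is then reduced to several scalar problems of Poisson type, each solved up to a constant factor by one linear relaxation sweep. The analysis also shows that $W^{1,p}_0(\Omega)$ is complemented in $W^{1,p}(\mathbb R^n)$ for every open set $\Omega$ and every $1<p<\infty$.

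*Key words:* Whitney extension problem, Sobolev space, trace space, auxiliary space, thin plate spline.

*Subject classification:* 46E35, 41A05, 65D05.

## 1. Introduction

This paper deals with the extension of data from an arbitrary set $E\subset\mathbb R^n$ to a function whose second derivatives are nearly as small as possible in $L^p$. The question, which originates in Whitney's work [18], is whether the extension can depend linearly on the data. Among the exponents $1<p<\infty$, it makes sense exactly when $p>n/2$, where point values are defined. For $p=2$ the optimal extension solves a biharmonic equation off $E$ and is linear. For other exponents it solves a nonlinear fourth-order problem.

For $p>n$ the answer is known to be positive. It was obtained in the plane by Israel [11] and Shvartsman [15], and for all dimensions and orders by Fefferman, Israel and Luli [8]. These proofs rely on the continuity of the gradient, which is lost when $p\le n$. In that range the known results concern special sets, such as Ahlfors regular sets [12] and finite subsets of a line in the plane [6]. Carruth and Israel [5] showed that the planar problem with $1<p<2$ contains an extension problem on weighted trees, and Fefferman and Klartag [9] solved such a problem on radially symmetric binary trees. The first-order theory has a similar gap. For $p\le n$, linear operators are known for thick sets [17], and for general compact sets with a loss of integrability [16].

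We treat all sets and all $\max\{1,n/2\}<p<\infty$. The approach has a parallel in the solvers of Zhang and Xu [20] for fourth-order finite element systems. Working in the auxiliary space framework [19], they showed that a mixed problem which fails as an approximation can still be equivalent in energy to the original one. A local correction and several Poisson solves then give an optimal preconditioner. A linear extension operator also needs only equivalence of energies, so a similar plan applies. Our mixed problem is posed for a vector field, not required to be a gradient, whose local means are tied to affine subspaces determined by the data.

Two technical results are needed. The first concerns scalar problems with arbitrary weights. It gives a linear solver and an explicit form equivalent to the Poincaré–Steklov energy. The second uses this form to lower the dimension of the affine subspaces until only scalar problems remain. We know of no earlier linear extension theorem for arbitrary sets with $p\le n$ and $p\ne2$.

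Section 2 states the model and auxiliary problems, and Section 3 collects facts about dyadic cubes and weighted trees. The scalar problem is solved in Section 4 and the constrained problem in Section 5. Section 6 contains the main results, Theorems 13–15. Section 7 applies them to thin plate splines, and Section 8 closes with remarks and bibliographic comments.

## 2. Model problems and auxiliary problems

### 2.1. Model problems

Throughout, $1<p<\infty$ and $p'=p/(p-1)$. The space $L^{m,p}$ consists of the functions $F\in W^{m,p}_{\rm loc}(\mathbb R^n)$ with $\|\nabla^mF\|_p<\infty$.

Let $m\ge2$ and $p>n/2$, so that $L^{m,p}\subset C^{m-2}$. Denote by $J_xF$ the Taylor polynomial of degree $m-2$ of $F$ at $x$. The trace of $F$ on a nonempty set $E$ is the family $(J_xF)_{x\in E}$. The traces form a space $X(E)$ with the seminorm
$$
\|f\|_E=\inf\{\|\nabla^mF\|_p:\ J_xF=f_x\ \text{ for all }x\in E\}.
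$$
The *first model problem* is to find a bounded linear right inverse of the trace map. The main case is $m=2$, where $f$ is simply the restriction of $F$ to $E$.

The *second model problem* asks the same for $W^{1,p}(\mathbb R^n)$ and a closed set $E$, with traces defined quasi-everywhere. By the theorem of Havin and Bagby [1, Theorem 9.1.3], the kernel of this trace map is $W^{1,p}_0(\Omega)$, where $\Omega=\mathbb R^n\setminus E$. Hence a bounded projection $\Pi$ onto $W^{1,p}_0(\Omega)$ gives the extension operator $F|_E\mapsto F-\Pi F$.

### 2.2. Dyadic cubes

Fix a lattice of half-open dyadic cubes in which every bounded set lies in some cube. An example is given by the cubes $2^k\big([0,1)^n+j+(-1)^k(\frac13,\dots,\frac13)\big)$ with $k\in\mathbb Z$ and $j\in\mathbb Z^n$.

For a cube $Q$, let $h_Q$ be its side, $\hat Q$ its parent, $\lambda Q$ its concentric dilate, and $G_Q$ the mean of a function $G$ over $Q$. Two cubes *touch* if their closures meet. We write $Q\sim R$ if they touch and have equal sides, which includes $Q=R$. The Hardy–Littlewood maximal operator is $\mathcal M$.

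### 2.3. Auxiliary problems

Let $I$ be a finite set, and let a dyadic cube $Q_i$ and a weight $w_i>0$ be given for each $i\in I$. We assume:

**A1.** Any two of the cubes $Q_i$ are equal or disjoint.

**A2.** $\sum_{i:\,Q_i=Q}w_i\le Kh_Q^{n-p}$ for every $Q$.

The *scalar problem* is to minimize, for given $y\in\mathbb R^I$, the energy
$$
\mathcal E(G,y)=\|\nabla G\|_p^p+\sum_{i\in I}w_i|G_{Q_i}-y_i|^p,\qquad G\in L^{1,p}. \tag{1}
$$

Let $X$ be a vector space of data. A *constraint of dimension $d$* is a family of affine subspaces $L(f)=\zeta(f)+V$ of $\mathbb R^N$, indexed by $f\in X$. Here $V$ is a fixed subspace of dimension $d$, and the *offset* $\zeta:X\to V^\perp$ is linear. Given constraints $L_i$ of a common dimension $d$, the *constrained problem* has the energy
$$
\mathcal J(G,f)=\|\nabla G\|_p^p+\sum_{i\in I}w_i\operatorname{dist}\big(G_{Q_i},L_i(f)\big)^p,\qquad G\in(L^{1,p})^N. \tag{2}
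$$

The symbols $\lesssim$, $\gtrsim$ and $\eqsim$ hide constants that depend only on $n$, $p$, $m$, $N$ and $K$. In particular, they are independent of $E$, of $I$ and of the individual cubes and weights.

## 3. Preliminaries: Carleson families and weighted trees

### 3.1. Carleson families

A family $\mathcal F$ of dyadic cubes is *Carleson* if $\sum_{Q\in\mathcal F,\,Q\subset R}|Q|\lesssim|R|$ for every dyadic cube $R$. The next two facts are standard.

**Lemma 1.** *Let $\mathcal F$ be a finite Carleson family. For measurable $u\ge0$ and numbers $b_Q\ge0$,*
$$
\sum_{Q\in\mathcal F}|Q|\inf_Qu\lesssim\int u,\qquad
\Big\|\sum_{Q\in\mathcal F}b_Q\mathbf 1_{2Q}\Big\|_p^p\lesssim\sum_{Q\in\mathcal F}|Q|\,b_Q^p.
$$

*Proof.* The cubes with $\inf_Qu>t$ have total volume $\lesssim|\{u>t\}|$, as one sees by passing to the maximal ones. Integration in $t$ gives the first bound. For the second, pair with $0\le\psi\in L^{p'}$ and use $\int_{2Q}\psi\lesssim|Q|\inf_Q\mathcal M\psi$. Then apply Hölder's inequality, the first bound with $u=(\mathcal M\psi)^{p'}$, and the maximal theorem. ∎

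**Lemma 2.** *Let $\mathcal F$ be Carleson. Let $\mathcal F^+$ consist of the dyadic cubes $R$ such that $5R$ meets $\partial S$ for some $S\in\mathcal F$ with $h_S\ge h_R/4$. Then $\mathcal F^+$ is Carleson.*

*Proof.* For any dyadic cube $S$ and $j\ge-2$, the cubes $R$ of side $2^{-j}h_S$ for which $5R$ meets $\partial S$ have total volume $\lesssim2^{-j}|S|$. The sum over $j$ is $\lesssim|S|$.

Now fix $Q$, and let $R\subset Q$ belong to $\mathcal F^+$ on account of $S$. If $h_S\le h_Q$, then $S\subset7Q$, and these cubes $S$ have total volume $\lesssim|Q|$. If $h_S>h_Q$, then $5R$ meets the boundary of one of the $7^n$ dyadic cubes of side $h_Q$ in $7Q$. Each case therefore contributes a volume $\lesssim|Q|$. ∎

### 3.2. The tree of a scalar problem

Assume A1, A2 and $I\ne\emptyset$, and choose a dyadic cube $Q_0$ containing all the $Q_i$. We form a tree from the dyadic subcubes of $Q_0$ by attaching each $i\in I$ as an additional child of $Q_i$. The elements of $I$ are called *terminals*. We write $t\preceq v$ if $t=v$ or $t$ is a descendant of $v$. A node $v$ is *live* if $i\preceq v$ for some terminal $i$. There are finitely many live nodes.

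We define capacities $C_v$ and numbers $\kappa_v$ from the bottom upward. For a terminal, let $C_i=w_i$ and $\kappa_i=1$. For a cube that is not live, let $C_Q=\kappa_Q=0$. For a live cube, let $C_Q^\downarrow$ be the sum of the capacities of its children, and put
$$
w_Q=h_Q^{n-p}\quad(Q\ne Q_0),\qquad w_{Q_0}=C^\downarrow_{Q_0}.
$$
Then $\kappa_Q\in(0,1)$ and $C_Q$ are determined by
$$
C_Q=w_Q\kappa_Q^{p-1}=(1-\kappa_Q)^{p-1}C_Q^\downarrow. \tag{3}
$$
Since $C_v\le w_v$, Assumption A2 gives $C_Q^\downarrow\le(2^p+K)h_Q^{n-p}$. Consequently, for live cubes,
$$
1-\kappa_Q\gtrsim1,\qquad w_Q\lesssim h_Q^{n-p},\qquad\kappa_{Q_0}=\tfrac12. \tag{4}
$$

Each live node $v$ carries a probability measure $\nu_v$ on $I$. For a terminal it is the point mass. For a cube it is $\nu_Q=\sum_t(C_t/C_Q^\downarrow)\nu_t$, summed over the live children $t$ of $Q$. We write $\nu_v(t)$ for the mass of $\{i:i\preceq t\}$. For live nodes $t\preceq v$, define
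$$
s(t,v)=\prod_{t\prec u\preceq v}(1-\kappa_u),\qquad
\tau(t,v)=\kappa_v\,s(t,v),\qquad
a_v=w_v\kappa_v^p=C_v\kappa_v.
$$
Iterating (3) along the path from $t$ to $v$ gives
$$
C_v\,\nu_v(t)=C_t\,s(t,v)^{p-1}. \tag{5}
$$
From now on, sums over nodes run over live nodes.

**Lemma 3.** *For all live nodes $v$ and $t$,*
$$
\sum_{u\succeq v}\tau(v,u)\le2,\qquad
\sum_{u\preceq t}a_u\,s(u,t)^{2p}\,\tau(u,t)^{1-p}\le w_t. \tag{6}
$$
*Moreover, let $b_t\ge0$ and $B(u,v)=\sum_{u\preceq t\preceq v}b_t$. Then*
$$
\sum_va_v\int B(i,v)^p\,d\nu_v(i)\lesssim\sum_tw_tb_t^p. \tag{7}
$$

*Proof.* For $0\le\kappa\le1$ and $\theta>0$, we have $\theta\kappa(1-\kappa)^\theta\le1-(1-\kappa)^\theta$ and $\kappa\le2(1-\sqrt{1-\kappa})$. Telescoping along a path yields
$$
\sum_{v\succeq t}\kappa_vs(t,v)^\theta\le1+\frac1\theta,\qquad
\sum_{t:\,u\preceq t\preceq v}\kappa_ts(t,v)^{1/2}\le2, \tag{8}
$$
and also
$$
\sum_{t:\,u\preceq t\preceq v}\kappa_ts(t,v)=1-\prod_{u\preceq t\preceq v}(1-\kappa_t). \tag{9}
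$$
The first bound in (6) is the first bound in (8) with $\theta=1$. By (5) and (9),
$$
\sum_{u\preceq t}a_us(u,t)^p=C_t\int\sum_{i\preceq u\preceq t}\kappa_us(u,t)\,d\nu_t(i)=C_t.
$$
The second sum in (6) is therefore at most $\kappa_t^{1-p}C_t=w_t$.

For (7), apply Hölder's inequality with the weights $\kappa_ts(t,v)^{1/2}$, and then (5):
$$
\int B(i,v)^p\,d\nu_v(i)\le2^{p-1}\sum_{t\preceq v}\nu_v(t)\big(\kappa_ts(t,v)^{1/2}\big)^{1-p}b_t^p
=\frac{2^{p-1}}{C_v}\sum_{t\preceq v}s(t,v)^{\frac{p-1}2}w_tb_t^p.
$$
Multiply by $a_v=C_v\kappa_v$, sum over $v$, and use (8) with $\theta=(p-1)/2$. ∎

## 4. A linear solver for the scalar problem

The minimum of (1) over $G$ plays the part of a Poincaré–Steklov energy. We show that it is equivalent to a weighted sum of differences, and that a linear operator attains it up to a constant.

**Theorem 4.** *Assume A1 and A2. There are a linear map $H:\mathbb R^I\to L^{1,p}$ and numbers $c_{ij}\ge0$ such that the form $\mathcal S(y)=\sum_{i\ne j}c_{ij}|y_i-y_j|^p$ satisfies*
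$$
\mathcal E(Hy,y)\lesssim\mathcal S(y)\lesssim\mathcal E(G,y)\qquad\text{for all }y\in\mathbb R^I,\ G\in L^{1,p}. \tag{10}
$$
*Moreover, $\sum_{j\ne i}c_{ij}\lesssim w_i$ for every $i$.*

*Proof.* If $I$ is empty, take $H=0$. Otherwise, (10) is proved in Lemmas 8 and 9 below. The last assertion follows from (10) with $G=0$ and $y=\mathbf 1_{\{i\}}$. ∎

### 4.1. Principal cubes

Let $A=2^{p'}$. We select *principal* cubes from the top downward, starting with $Q_0$. A principal cube $S$ receives the relaxation parameter
$$
\omega_S=\min\{1,\,2pA\kappa_S\}.
$$
It is called *thick* if $\omega_S=1$ and *thin* otherwise. By (4), $Q_0$ is thick. The *successors* of $S$, which are declared principal in turn, are as follows.

- If $S$ is thick, they are its $2^n$ dyadic children.
- If $S$ is thin and live, they are the maximal dyadic cubes $Q\subset S$ with $\nu_S(Q)>2|Q|/|S|$.
- If $S$ is not live, there are none.

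The selection is finite. The successors of a thin cube $S$ have total volume at most $|S|/2$.

All other dyadic cubes, including those not contained in $Q_0$, have $\omega=0$ and count as not thick. For a dyadic cube $t\subset Q_0$, let $t^*$ be the smallest principal cube containing $t$. If $t$ is not thick, then $t^*$ is thin. For live nodes $v\preceq z$, set
$$
\sigma(v,z)=\prod_{v\prec t\prec z}(1-\omega_t).
$$

**Lemma 5.** *It holds that $\sigma(v,z)\lesssim s(v,z)^{2p}$.*

*Proof.* Let $S$ be thin, and let $Q$ be a live cube with $Q^*=S$. Every $t$ with $Q\preceq t\preceq S$ satisfies $\nu_S(t)\le2|t|/|S|$. By (3) and (5), this reads
$$
\kappa_ts(t,S)\le2^{1/(p-1)}\kappa_S\,(h_t/h_S)^{p'}.
$$
Summing over $t$ and using (9), we obtain
$$
\prod_{Q\preceq t\preceq S}(1-\kappa_t)\ge1-A\kappa_S\ge\tfrac12. \tag{11}
$$
Bernoulli's inequality gives $(1-A\kappa_S)^{2p}\ge1-\omega_S$.

We may assume that $v\ne z$ and that no cube strictly between $v$ and $z$ is thick, since otherwise the claim is trivial. Group these cubes $t$ according to $t^*$. Every group, except possibly the highest, contains its principal cube, and on such a group $\prod(1-\omega_t)\le\prod(1-\kappa_t)^{2p}$. On the highest group, $\prod(1-\kappa_t)\ge1/2$ by (11). Finally, $1-\kappa_z\gtrsim1$ by (4). ∎

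Let $\mathcal B$ be the family of principal cubes $R$ such that $5R$ contains a dyadic cube $t$ that is not thick and has $h_R/4\le h_t\le h_R$.

**Lemma 6.** *The family $\mathcal B$ is Carleson.*

*Proof.* Remove from each thin cube $S$ its successors. The remaining sets are pairwise disjoint and have measure at least $|S|/2$. Hence the thin cubes form a Carleson family.

Their successors do as well. Indeed, inside a dyadic cube $Q$, those whose predecessor lies in $Q$ are controlled by the preceding bound, and the others are pairwise disjoint. Thus the family $\mathcal F$ consisting of $Q_0$, the thin cubes and their successors is Carleson. By Lemma 2, it suffices to show that $\mathcal B\subset\mathcal F^+$.

Thin cubes belong to $\mathcal F\subset\mathcal F^+$. Let $R\in\mathcal B$ be thick, with $t$ as in the definition of $\mathcal B$. Choose $S\in\mathcal F$ as follows.

- If $t\not\subset Q_0$, let $S=Q_0$.
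- If $t\subset Q_0$ and $R\not\subset t^*$, let $S=t^*$.
- If $t\subset Q_0$ and $R\subset t^*$, let $S$ be the successor of the thin cube $t^*$ that contains $R$.

In each case $h_S\ge h_R/4$, and $S$ contains exactly one of the cubes $R$ and $t$. Therefore $5R$ meets $\partial S$. ∎

### 4.2. The relaxation sweep

Let $\varphi_{Q_0}\equiv1$. For $Q\ne Q_0$, let $\varphi_Q$ be a smooth function supported in the interior of $2Q$, with
$$
0\le\varphi_Q\le1,\qquad\varphi_Q=1\ \text{ on }\tfrac32Q,\qquad|\nabla\varphi_Q|\lesssim h_Q^{-1}.
$$
For a live node $v$, put $y_v=\int y\,d\nu_v$.

List the live principal cubes in order of nonincreasing side. Starting from $U=0$, perform for each listed cube the update
$$
U\leftarrow U+\omega_Q\varphi_Q\,(y_Q-U). \tag{12}
$$
The final iterate is $Hy$. It is smooth, constant outside a compact set, and linear in $y$.

Let $\mathcal A$ consist of the listed cubes $Q\ne Q_0$ such that $3Q$ contains a dyadic cube of side $h_Q/2$ that is not thick. Then $\mathcal A\subset\mathcal B$. Let $\mathcal V=\mathcal A\cup I$, and use the following notation.

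- For $v\in\mathcal A$, let $D_v=2v$, and let $U^v$ be the iterate just before the update at $v$.
- For $i\in I$, let $D_i=\frac12Q_i$, $h_i=h_{Q_i}$ and $U^i=Hy$.

In both cases $\varphi_t=1$ on $D_v$ for all $t\succ v$.

The first update gives $U\equiv y_{Q_0}$. Hence $U^v(x)$ is a convex combination
$$
U^v(x)=\sum_R\Lambda_{vR}(x)\,y_R,\qquad
\Lambda_{vR}=\omega_R\varphi_R\prod_{R'\text{ after }R}(1-\omega_{R'}\varphi_{R'}), \tag{13}
$$
where $R$ and $R'$ run over the updates that produce $U^v$. Put $\lambda_{vR}=\sup_{D_v}\Lambda_{vR}$ and $\mathcal R_v=\{R:\lambda_{vR}>0\}$.

Every $R\in\mathcal R_v$ has $h_R\ge h_v$. For $v\in\mathcal A$ this follows from the ordering. For $v=i$, a live cube $R$ with $h_R<h_i$ is disjoint from $Q_i$ by A1, so $\varphi_R=0$ on $D_i$. We may therefore define $z_{vR}$ as the cube $z\succeq v$ of side $h_R$.

**Lemma 7.** *Let $v\in\mathcal V$.*

1. *If $R\in\mathcal R_v$, then $R\sim z_{vR}$, $\ \lambda_{vR}\le\omega_R\,\sigma(v,z_{vR})$, and $R\in\mathcal B$.*
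2. *For every $t\succeq v$, it holds that $\sum_{R\in\mathcal R_v,\ z_{vR}\succeq t}\lambda_{vR}\lesssim\sigma(v,t)$.*

*Proof.* Write $z=z_{vR}$. Since $D_v\subset2z$ and $\varphi_R$ does not vanish identically on $D_v$, we have $R\sim z$. The principal cubes strictly between $v$ and $z$ are updated after $R$, and their cut-off functions equal one on $D_v$. This gives the bound on $\lambda_{vR}$, and in particular $\sigma(v,z)>0$.

To see that $R\in\mathcal B$, we find a suitable cube that is not thick in $3z\subset5R$. If $v\in\mathcal A$ and $z\in\{v,\hat v\}$, the definition of $\mathcal A$ provides one. If $v=i$ and $z=Q_i$, take any dyadic child of $Q_i$, which is not live by A1. In the remaining case, take the child of $z$ on the path to $v$, which is not thick because $\sigma(v,z)>0$.

For the second part we may assume that $t$ is a cube, since the cases $t=i$ and $t=Q_i$ coincide. Let $u_R=\omega_R\inf_{D_v}\varphi_R$ and $\rho_R=\prod_{R'\text{ after }R}(1-u_{R'})$, with $R$ and $R'$ as in (13). The gradient bound on $\varphi_R$ gives
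$$
\lambda_{vR}\le u_R\rho_R+C\,(h_v/h_R)\,\rho_R.
$$
The cubes with $h_R\ge h_t$ form an initial segment of the list, and $\rho_R\le\sigma(v,t)$ for each of them. Over this segment, the sum of $u_R\rho_R$ telescopes and is at most the last $\rho_R$. The sum of $h_v/h_R$ over $\mathcal R_v$ is bounded, because $\mathcal R_v$ contains at most $3^n$ cubes of each side. ∎

### 4.3. An equivalent Poincaré–Steklov form

For $R\in\mathcal R_v$, set
$$
\mu_{vR}=\lambda_{vR}^p\big(\lambda_{vR}+\tau(v,z_{vR})\big)^{1-p}
\le\min\big\{\lambda_{vR},\ \lambda_{vR}^p\,\tau(v,z_{vR})^{1-p}\big\}. \tag{14}
$$
Define
$$
\mathcal S(y)=\sum_{v\in\mathcal V}a_v\sum_{R\in\mathcal R_v}\mu_{vR}\iint|y_i-y_j|^p\,d\nu_v(i)\,d\nu_R(j). \tag{15}
$$
This has the form required in Theorem 4.

**Lemma 8.** *It holds that $\mathcal E(Hy,y)\lesssim\mathcal S(y)$.*

*Proof.* Let $d_v=\sup_{D_v}|y_v-U^v|$. Differentiating (12), we find
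$$
\nabla Hy=\sum_{Q\ne Q_0}\omega_Q\,(y_Q-U^Q)\,\nabla\varphi_Q\prod_{R\text{ after }Q}(1-\omega_R\varphi_R),
$$
where $Q$ runs over the listed cubes and $U^Q$ is the iterate before the update at $Q$. If $Q\notin\mathcal A$, then $2Q$ is covered by smaller thick cubes, and the product vanishes there. Since $\mathcal A$ is Carleson and $\omega_Q\lesssim\kappa_Q$, Lemma 1 gives
$$
\|\nabla Hy\|_p^p\lesssim\Big\|\sum_{Q\in\mathcal A}\kappa_Qh_Q^{-1}d_Q\mathbf 1_{2Q}\Big\|_p^p\lesssim\sum_{Q\in\mathcal A}a_Qd_Q^p.
$$
By the Poincaré inequality,
$$
|(Hy)_{Q_i}-y_i|^p\lesssim d_i^p+h_i^{p-n}\int_{Q_i}|\nabla Hy|^p.
$$
Together with A1, A2 and $a_i=w_i$, these bounds give $\mathcal E(Hy,y)\lesssim\sum_{v\in\mathcal V}a_vd_v^p$.

By (13), $d_v\le\sum_{R\in\mathcal R_v}\lambda_{vR}|y_v-y_R|$. Lemma 7 and (6) show that
$$
\sum_{R\in\mathcal R_v}\big(\lambda_{vR}+\tau(v,z_{vR})\big)\lesssim1.
$$
Hölder's inequality therefore gives $d_v^p\lesssim\sum_R\mu_{vR}|y_v-y_R|^p$. Jensen's inequality completes the proof. ∎

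**Lemma 9.** *It holds that $\mathcal S(y)\lesssim\mathcal E(G,y)$ for every $G\in L^{1,p}$.*

*Proof.* Let $g_Q$ be the supremum of the means of $|\nabla G|$ over $3Q'$, taken over all dyadic cubes $Q'\supset Q$, and let $\gamma_Q=h_Qg_Q$. Then
$$
g_{\hat Q}\le g_Q\lesssim\inf_Q\mathcal M|\nabla G|.
$$
If $z\sim R$, then $g_z\le2^ng_R$, because $z'\sim R'$ implies $3z'\subset3\widehat{R'}$. The Poincaré inequality on $3Q$ gives $|G_Q-G_R|\lesssim\gamma_Q$ when $R=\hat Q$ or $R\sim Q$.

We first retain only a summable part of the $\gamma_Q$. For $Q\subsetneq Q_0$, put $b_Q=\gamma_Q$ if
$$
g_{\hat Q}\le2^k<g_Q\le2^{k+1}\quad\text{for some integer }k.
$$
Put $b_Q=0$ for all other cubes, and $b_i=|y_i-G_{Q_i}|$ for terminals. The cubes selected with the same $k$ are pairwise disjoint, and $\mathcal M|\nabla G|\gtrsim2^k$ on them. By the maximal theorem,
$$
\sum_tw_tb_t^p\lesssim\sum_iw_ib_i^p+\sum_k2^{kp}\big|\{\mathcal M|\nabla G|>c2^k\}\big|\lesssim\mathcal E(G,y). \tag{16}
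$$

Let $z$ be a cube and $i\preceq z$. Cut the chain of cubes from $Q_i$ to $z$ just above each selected cube. On each piece, $g$ varies by a factor of at most two, so the sum of $\gamma$ is at most four times its value at the largest cube of the piece. That cube is selected or equals $z$. With $B$ as in Lemma 3, it follows that
$$
|y_i-G_z|\lesssim B(i,z)+\gamma_z.
$$
Consequently, for $R\in\mathcal R_v$, $i\preceq v$ and $j\preceq R$,
$$
|y_i-y_j|\lesssim B(i,v)+B(v,z_{vR})+B(j,R)+\gamma_R. \tag{17}
$$
We insert (17) into (15) and estimate the four contributions.

The first is $\lesssim\mathcal E(G,y)$ by (7)  and (16), because $\sum_R\mu_{vR}\lesssim1$.

For the second, Hölder's inequality and (6) give
$$
B(v,z)^p\le2^{p-1}\sum_{v\preceq t\preceq z}\tau(v,t)^{1-p}b_t^p.
$$
Using (14), the second part of Lemma 7, Lemma 5 and (6), we obtain
$$
\sum_{v\in\mathcal V}a_v\sum_R\mu_{vR}B(v,z_{vR})^p
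\lesssim\sum_tb_t^p\sum_{v\preceq t}a_v\,s(v,t)^{2p}\tau(v,t)^{1-p}
\le\sum_tw_tb_t^p.
$$

For the last two, fix $R$. By (14), the first part of Lemma 7, Lemma 5 and (6),
$$
\sum_{v:\,R\in\mathcal R_v}a_v\mu_{vR}
\le\omega_R^p\sum_{z\sim R}\ \sum_{v\preceq z}a_v\,\sigma(v,z)^p\tau(v,z)^{1-p}
\lesssim\omega_R^p\sum_{z\sim R}w_z\lesssim a_R.
$$
Here we used $\sigma^p\le\sigma$, and $w_z=w_R$ for live $z\sim R$. Only cubes $R\in\mathcal B$ occur. The two contributions are thus bounded by a constant times
$$
\sum_Ra_R\int B(j,R)^p\,d\nu_R(j)+\sum_{R\in\mathcal B}|R|\,g_R^p.
$$
The first sum is controlled by (7) and (16). The second is $\lesssim\|\mathcal M|\nabla G|\|_p^p\lesssim\|\nabla G\|_p^p$ by Lemmas 1 and 6. ∎

Applied componentwise, Theorem 4 also holds for $y_i\in\mathbb R^N$. We keep the notation $H$, $\mathcal E$ and $\mathcal S$ in that case.

## 5. Reduction of the constrained problem to scalar problems

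### 5.1. Pairs of constraints

Let $P_V$ denote the orthogonal projection onto $V$. The nearest point of $L(f)=\zeta(f)+V$ to $\xi$ is $\pi\xi=P_V\xi+\zeta(f)$, which is linear in the pair $(\xi,f)$.

**Lemma 10.** *Let $L$ and $L'$ be constraints of dimension $d\ge1$, with nearest point maps $\pi$ and $\pi'$. There are numbers $\vartheta_1,\dots,\vartheta_d\in[0,1]$, constraints $L^1,\dots,L^d$ of dimension $d-1$, and a linear map $r:X\to\mathbb R^N$ such that*
$$
\Phi(\xi,f)=|r(f)|^p+\sum_{l=1}^d\vartheta_l^p\operatorname{dist}\big(\xi,L^l(f)\big)^p
$$
*satisfies*
$$
|\pi\xi-\pi'\xi|^p\lesssim\Phi(\xi,f)\quad(\xi\in\mathbb R^N),\qquad
\Phi(\eta,f)\lesssim\operatorname{dist}\big(\eta,L'(f)\big)^p\quad(\eta\in L(f)). \tag{18}
$$
*The vector $r(f)$ and the offsets of the $L^l(f)$ are linear functions of the offsets of $L(f)$ and $L'(f)$.*

*Proof.* Let $L=\zeta+V$ and $L'=\zeta'+V'$. By the singular value decomposition, $V$ has an orthonormal basis $e_1,\dots,e_d$ with $P_{V'^\perp}e_l=\vartheta_ln_l$, where the vectors $n_l$ with $\vartheta_l>0$ are orthonormal. Write
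$$
P_{V'^\perp}\zeta-\zeta'=r-\sum_{\vartheta_l>0}\vartheta_lq_ln_l,
$$
with $r$ orthogonal to those vectors, and put $q_l=0$ if $\vartheta_l=0$. Both $r$ and $q_l$ are linear in $(\zeta,\zeta')$. Define $L^l=\{\eta\in L:\eta\cdot e_l=q_l\}$. For $\eta\in L$,
$$
\operatorname{dist}(\eta,L')^2=|r|^2+\sum_l\vartheta_l^2(\eta\cdot e_l-q_l)^2=|r|^2+\sum_l\vartheta_l^2\operatorname{dist}(\eta,L^l)^2. \tag{19}
$$
This proves the second inequality in (18).

For the first, let $\eta=\pi\xi$. Then
$$
\pi\xi-\pi'\xi=(\eta-\pi'\eta)-P_{V'}(\xi-\eta),\qquad\xi-\eta\in V^\perp.
$$
The maps $P_V|_{V'}$ and $P_{V'}|_V$ are adjoint and act between spaces of equal dimension, so they have the same singular values. Hence
$$
\|P_{V'}|_{V^\perp}\|=\|P_{V^\perp}|_{V'}\|=\|P_{V'^\perp}|_V\|=\max_l\vartheta_l.
$$
Since $L^l\subset L$, both $|\xi-\eta|$ and $\operatorname{dist}(\eta,L^l)$ are at most $\operatorname{dist}(\xi,L^l)$. The claim now follows from (19). ∎

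### 5.2. Lowering the dimension

**Theorem 11.** *Assume A1 and A2, and let the constraints in (2) have dimension $d$. There are a linear map $Z:X\to(L^{1,p})^N$ and finitely many linear functionals $\ell_k$ on $X$ such that*
$$
\mathcal J(Zf,f)\lesssim\sum_k|\ell_k(f)|^p\lesssim\mathcal J(G,f)\qquad\text{for all }f\text{ and }G. \tag{20}
$$
*Each $\ell_k$ depends on at most $2^{d+1}$ of the offsets $\zeta_i(f)$.*

*Proof.* We use induction on $d$. Let $H$ and $c_{ij}$ be given by Theorem 4. If $d=0$, then $\mathcal J(G,f)=\mathcal E(G,\zeta(f))$. We take $Zf=H\zeta(f)$, and as functionals the components of $c_{ij}^{1/p}(\zeta_i-\zeta_j)$.

Let $d\ge1$. Apply Lemma 10 to each ordered pair $(L_i,L_j)$ with $i\ne j$, and mark the resulting objects with the subscript $ij$. Define
$$
\mathcal J'(G,f)=\|\nabla G\|_p^p+\sum_{i\ne j}\sum_lc_{ij}\vartheta_{ijl}^p\operatorname{dist}\big(G_{Q_i},L^l_{ij}(f)\big)^p,\qquad
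\Theta(f)=\sum_{i\ne j}c_{ij}|r_{ij}(f)|^p,
$$
omitting terms of weight zero. Since $\sum_jc_{ij}\lesssim w_i$, the energy $\mathcal J'$ is that of a constrained problem of dimension $d-1$ which satisfies A1 and A2 with a new constant $K'\lesssim1$.

Given $G$ and $f$, put $y_i=\pi_iG_{Q_i}\in L_i(f)$. We claim that
$$
\mathcal J(Hy,f)\lesssim\mathcal J'(G,f)+\Theta(f)\lesssim\mathcal J(G,f). \tag{21}
$$

For the right inequality, (18) and $y_j\in L_j(f)$ give
$$
\Phi_{ij}(G_{Q_i},f)\lesssim\Phi_{ij}(y_i,f)+|G_{Q_i}-y_i|^p\lesssim|y_i-y_j|^p+|G_{Q_i}-y_i|^p.
$$
Multiply by $c_{ij}$ and sum. By Theorem 4, the result is $\lesssim\mathcal E(G,y)=\mathcal J(G,f)$.

For the left inequality, note that $\mathcal J(Hy,f)\le\mathcal E(Hy,y)\lesssim\mathcal S(y)$. Since $\pi_j$ is a contraction, (18) gives
$$
|y_i-y_j|^p\lesssim|\pi_iG_{Q_i}-\pi_jG_{Q_i}|^p+|G_{Q_i}-G_{Q_j}|^p\lesssim\Phi_{ij}(G_{Q_i},f)+|G_{Q_i}-G_{Q_j}|^p.
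$$
Theorem 4, applied to the data $(G_{Q_i})_{i\in I}$, shows that $\sum c_{ij}|G_{Q_i}-G_{Q_j}|^p\lesssim\|\nabla G\|_p^p$. This proves (21).

Let $Z'$ and $\ell'_k$ be given by the induction hypothesis for $\mathcal J'$. Define
$$
Zf=Hy,\qquad y_i=\pi_i\big((Z'f)_{Q_i}\big),
$$
which is linear in $f$. As functionals take the $\ell_k'$ and the components of $c_{ij}^{1/p}r_{ij}$. Then (20) follows from (21). Each new offset and each $r_{ij}$ depends on two old offsets, which gives the bound $2^{d+1}$. The induction has at most $N$ steps, so all constants remain under control. ∎

## 6. Linear extension operators for the model problems

### 6.1. First model problem

Let $m\ge2$ and $\max\{1,n/2\}<p<\infty$. Let $N$ be the number of multi-indices of order $m-1$, so that $N=n$ when $m=2$. The auxiliary field $G=(G^\alpha)_{|\alpha|=m-1}$ stands in for $\nabla^{m-1}F$, with no compatibility condition between its components.

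**Lemma 12.** *Let $E$ be finite with at least two points. There are a constrained problem of dimension $N-1$ over $X(E)$, satisfying A1 and A2 with $K$ depending only on $n,m,p$, and a linear map $(G,f)\mapsto W(G,f)\in L^{m,p}$ with the following properties.*

1. *$W(G,f)$ has trace $f$, and $\|\nabla^mW(G,f)\|_p^p\lesssim\mathcal J(G,f)$.*
2. *If $F\in L^{m,p}$ has trace $f$, then $\mathcal J(\nabla^{m-1}F,f)\lesssim\|\nabla^mF\|_p^p$.*
3. *Each offset depends on the data at two points of $E$.*

*Proof.* Let $\mathcal W$ be the family of maximal dyadic cubes $Q$ with $\#(E\cap3Q)\le1$. It is a locally finite partition of $\mathbb R^n$. Touching cubes of $\mathcal W$ have sides within a factor of two. Indeed, $h_{Q'}\le h_Q/4$ would imply $3\widehat{Q'}\subset3Q$, contrary to the maximality of $Q'$. Hence there is a smooth partition of unity $\{\psi_Q\}$ with $\operatorname{supp}\psi_Q\subset\frac54Q$ and $|\nabla^k\psi_Q|\lesssim h_Q^{-k}$ for $k\le m$. Only the functions belonging to cubes that touch $Q$ can be nonzero on $Q$.

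Choose $x_Q\in E\cap3\hat Q$, taking the point of $E\cap3Q$ when there is one. If $h_Q$ is at least the side of a fixed dyadic cube containing $E$, then $E\cap3Q=\emptyset$ and $E\subset3\hat Q$. For all these cubes we choose the same point. Thus $x_Q\ne x_{Q'}$ for only finitely many touching pairs. For every touching pair, $x_Q$ and $x_{Q'}$ lie in $17Q$.

For $\xi\in\mathbb R^N$, define the polynomial
$$
p_{Q,\xi}(x)=f_{x_Q}(x)+\sum_{|\alpha|=m-1}\frac{\xi^\alpha}{\alpha!}(x-x_Q)^\alpha.
$$
Let $I$ consist of the triples $i=(Q,Q',\beta)$ with $Q,Q'\in\mathcal W$ touching, $x_Q\ne x_{Q'}$ and $|\beta|\le m-2$. Put $Q_i=Q$ and
$$
\varrho_i(\xi,f)=\partial^\beta\big(p_{Q,\xi}-f_{x_{Q'}}\big)(x_{Q'}).
$$
This equals $\eta_i\cdot\xi$ plus a linear function of $(f_{x_Q},f_{x_{Q'}})$, where $\eta_i$ is a fixed vector with $0<|\eta_i|\lesssim h_Q^{m-1-|\beta|}$. Set
$$
L_i(f)=\{\xi:\varrho_i(\xi,f)=0\},\qquad w_i=h_Q^{n-(m-|\beta|)p}|\eta_i|^p\lesssim h_Q^{n-p}.
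$$
Then A1, A2 and the third property hold, and
$$
w_i\operatorname{dist}\big(\xi,L_i(f)\big)^p=h_Q^{n-(m-|\beta|)p}\,|\varrho_i(\xi,f)|^p. \tag{22}
$$

Write $p_Q=p_{Q,G_Q}$ and define $W(G,f)=\sum_Q\psi_Qp_Q$. If $x\in E\cap\operatorname{supp}\psi_Q$, then $x_Q=x$. Hence $W(G,f)$ has trace $f$. On $Q$ we have $W-p_Q=\sum_{Q'}\psi_{Q'}(p_{Q'}-p_Q)$, and therefore
$$
\int_Q|\nabla^mW|^p\lesssim\sum_{Q'\text{ touching }Q}\ \sum_{|\beta|\le m-1}h_Q^{n-(m-|\beta|)p}\,\big|\partial^\beta(p_Q-p_{Q'})(x_{Q'})\big|^p.
$$
The terms with $|\beta|\le m-2$ vanish if $x_Q=x_{Q'}$, and otherwise equal (22) at $\xi=G_Q$. The terms with $|\beta|=m-1$ are bounded by
$$
h_Q^{n-p}|G_Q-G_{Q'}|^p\lesssim\int_Q(\mathcal M|\nabla G|)^p.
$$
Summing over $Q$ proves the first property.

For the second, fix $q$ with $\max\{1,n/2\}<q<p$. By the Sobolev–Poincaré inequality on $17Q$, there is a polynomial $P$ of degree at most $m-1$ such that
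$$
\sum_{k\le m-2}h_Q^k\sup_{17Q}|\nabla^k(F-P)|+h_Q^{m-1}\big|(\nabla^{m-1}(F-P))_Q\big|
\lesssim h_Q^m\inf_Q\big(\mathcal M|\nabla^mF|^q\big)^{1/q}.
$$
The functional $\varrho_i$ vanishes when $\xi=\nabla^{m-1}P$ and the data are the trace of $P$. So at $\xi=(\nabla^{m-1}F)_Q$, the quantity (22) is $\lesssim\int_Q(\mathcal M|\nabla^mF|^q)^{p/q}$. Sum over $i$ and apply the maximal theorem in $L^{p/q}$. ∎

**Theorem 13.** *Let $m\ge2$, $\max\{1,n/2\}<p<\infty$, and let $E\subset\mathbb R^n$ be any nonempty set. There is a linear map $T:X(E)\to L^{m,p}$ such that $Tf$ has trace $f$ and*
$$
\|\nabla^mTf\|_p\le C(n,m,p)\,\|f\|_E.
$$
*In particular, the restriction map from $L^{2,p}(\mathbb R^n)$ to $E$ has a linear right inverse of norm at most $C(n,p)$.*

*Proof.* If $E=\{x\}$, take $Tf=f_x$. For other finite sets, let $Z$ be given by Theorem 11 for the problem of Lemma 12, and put $Tf=W(Zf,f)$. For every $F$ with trace $f$,
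$$
\|\nabla^mTf\|_p^p\lesssim\mathcal J(Zf,f)\lesssim\sum_k|\ell_k(f)|^p\lesssim\mathcal J(\nabla^{m-1}F,f)\lesssim\|\nabla^mF\|_p^p. \tag{23}
$$

For general $E$, let $\mathcal N$ be the space of polynomials of degree at most $m-1$ with zero trace on $E$. Choose a finite set $E_0\subset E$ that determines the same space. Then choose finite sets $E_0\subset E_1\subset\cdots$ whose union is a dense subset of $E$. Let $T_k$ be the operator for $E_k$, and let $P_{\mathcal N}$ be the orthogonal projection onto $\mathcal N$ in $L^2$ of the unit ball. The functions
$$
F_k=(1-P_{\mathcal N})\,T_k(f|_{E_k})
$$
have trace $f$ on $E_k$, and they satisfy $P_{\mathcal N}F_k=0$ and $\|\nabla^mF_k\|_p\lesssim\|f\|_E$.

On every large ball $B$, the expression
$$
\|\nabla^mF\|_{L^p(B)}+\sum_{x\in E_0}|J_xF|+|P_{\mathcal N}F|
$$
is an equivalent norm on $W^{m,p}(B)$, because it vanishes on no nonzero polynomial of degree at most $m-1$. Thus $(F_k)$ is bounded in each of these reflexive spaces.

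Define $Tf$ as its weak limit along a fixed free ultrafilter. Then $T$ is linear, and the bound follows from lower semicontinuity. The maps $J_x$ are weakly continuous, so $Tf$ has trace $f$ on $\bigcup_kE_k$. By continuity, it has trace $f$ on $E$. ∎

The chain (23) also describes the trace seminorm.

**Theorem 14.** *Let $m$ and $p$ be as above, and let $E$ be finite. There are finitely many linear functionals $\ell_k$, each depending on the data at no more than $2^{N+1}$ points, such that*
$$
\|f\|_E^p\eqsim\sum_k|\ell_k(f)|^p.
$$
*For $m=2$, each functional involves at most $2^{n+1}$ values of $f$.*

*Proof.* For a single point the seminorm vanishes. Otherwise, take the infimum over $F$ in (23), and note that $\|f\|_E\le\|\nabla^mTf\|_p$. Each functional involves at most $2^N$ offsets, and each offset involves two points. ∎

### 6.2. Second model problem

**Theorem 15.** *Let $1<p<\infty$, and let $\Omega\subset\mathbb R^n$ be any open set. There is a linear projection of $W^{1,p}(\mathbb R^n)$ onto $W^{1,p}_0(\Omega)$ of norm at most $C(n,p)$. Consequently, the trace of $W^{1,p}(\mathbb R^n)$ on any closed set admits a bounded linear extension operator.*

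*Proof.* Suppose first that $\Omega$ is bounded. Let $\delta(x)=\operatorname{dist}(x,\mathbb R^n\setminus\Omega)$, $h=2^{-j}$ and $\chi=\min\{1,(\delta/h-1)_+\}$. Take as $Q_i$ the dyadic cubes of side $h$ that meet $\{h\le\delta\le2h\}$, with $w_i=h^{n-p}$. For $F\in W^{1,p}(\mathbb R^n)$, put
$$
y_i=F_{Q_i},\qquad u=F-Hy,\qquad\Pi_jF=\chi u\in W^{1,p}_0(\Omega).
$$
Theorem 4 gives $\mathcal E(Hy,y)\lesssim\mathcal E(F,y)=\|\nabla F\|_p^p$. The Poincaré inequality gives
$$
h^{-p}\int_{Q_i}|u|^p\lesssim\int_{Q_i}|\nabla u|^p+w_i|(Hy)_{Q_i}-y_i|^p.
$$
Since $|\nabla\chi|\le h^{-1}\mathbf 1_{\bigcup Q_i}$ almost everywhere, it follows that $\|\nabla\Pi_jF\|_p\lesssim\|\nabla F\|_p$.

If $F\in C_c^\infty(\Omega)$, then $y=0$ and $\Pi_jF=F$ for all large $j$. The weak limit $\Pi^\Omega F$ of $\Pi_jF$ along a free ultrafilter therefore defines a projection onto $W^{1,p}_0(\Omega)$ with the same gradient bound.

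For general $\Omega$, take unit balls $B_l$ of bounded overlap and a subordinate smooth partition of unity $\{\chi_l\}$ with uniformly bounded gradients. Define
$$
\Pi F=\sum_l\Pi^{\Omega\cap B_l}(\chi_lF).
$$
Friedrichs' inequality on $B_l$ and the bounded overlap show that $\Pi$ maps $W^{1,p}(\mathbb R^n)$ into $W^{1,p}_0(\Omega)$ with norm $\lesssim1$. If $F\in W^{1,p}_0(\Omega)$, then $\chi_lF\in W^{1,p}_0(\Omega\cap B_l)$, so $\Pi F=F$. The last assertion follows as in Section 2.1. ∎

## 7. An example: thin plate splines

Let $m=p=2$ and $n\in\{2,3\}$, and let $E$ be finite. Then $\|f\|_E^2=f^{\mathsf T}A_Ef$ is the bending energy of the spline that interpolates $f$. The matrix $A_E$ is in general dense.

**Corollary 16.** *For every finite set $E$, there is a positive semidefinite matrix $B_E$ with $O(\#E)$ nonzero entries such that*
$$
c\,B_E\le A_E\le C\,B_E.
$$
*All constants are absolute. No separation or uniformity of the points is assumed.*

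*Proof.* By Theorem 14, $A_E$ is spectrally equivalent to $M=\sum_k\ell_k\ell_k^{\mathsf T}$, where each vector $\ell_k$ has at most $16$ nonzero entries. The theorem of Batson, Spielman and Srivastava [3], applied on the range of $M$, provides weights $t_k\ge0$, at most $4\,\#E$ of them nonzero, such that $M\le\sum_kt_k\ell_k\ell_k^{\mathsf T}\le9M$. Take this weighted sum as $B_E$. ∎

## 8. Concluding remarks

The purpose of this paper was to find linear extension operators for Sobolev data on sets without any structure. We have obtained:

- such operators for $L^{2,p}(\mathbb R^n)$ for every $1<p<\infty$ at which point values are defined, and for jets of order $m-2$ in $L^{m,p}(\mathbb R^n)$ in the same range;
- such operators for $W^{1,p}(\mathbb R^n)$ on every closed set, for every $1<p<\infty$;
- a formula for the trace seminorm on finite sets by functionals that involve a bounded number of points.

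The following questions are not settled here:

- the case $m\ge3$ and $p\le n$ when only function values are prescribed;
- traces of $W^{2,p}(\mathbb R^n)$ for $p\le n/2$;
- the computation of the operators, and of the matrix $B_E$, in nearly linear time.

### Bibliographic comments

The plan of combining an inexact mixed problem, a local correction and scalar second-order problems resembles that of Zhang and Xu [20]. There is also a second parallel with their paper. They identify the normal derivatives of functions in $H^2\cap H^1_0$ on a polygon with the functions $\lambda$ for which $\lambda\mathbf n\in H^{1/2}$. The jump of $\mathbf n$ at a corner then produces the $H^{1/2}_{00}$ norms on the edges. In Section 5, the angles between affine subspaces produce new lower-order terms in the same way, with $\mathcal S$ in place of the $H^{1/2}$ seminorm.

The passage from second-order traces to selections of affine subspaces, and the induction on their dimension, go back to Shvartsman [13] and to Brudnyi and Shvartsman [4] in the Lipschitz setting. Shvartsman [15] developed a Sobolev version in the plane for $p>2$, together with a trace formula involving boundedly many points. It rests on his treatment [14] of the sum of $L^{1,p}$ and a weighted $L^p$ space for $p>n$, which is the closest predecessor of Theorem 4. Lemma 12 uses the classical patching of Whitney [18]. The new ingredient is Theorem 4 for $p\le n$, in a form that allows the induction to be carried out in every dimension.

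For quadratic energies on graphs, the analogue of Theorem 4 is the familiar fact that a Schur complement of a Laplacian is again a Laplacian; see, for example, [7]. The recursion (3) is the series law for nonlinear resistors, and inequalities of the type in Lemma 3 are well known on trees; see [2]. The connection between trees and the present problem is due to [5, 9]. The use of dyadic sums for Sobolev capacities follows Hedberg and Wolff [10], and principal cubes are a standard device in the theory of weighted inequalities.

## References

1. D. R. Adams and L. I. Hedberg, *Function Spaces and Potential Theory*, Springer, 1996.
2. N. Arcozzi, R. Rochberg and E. Sawyer, Carleson measures for analytic Besov spaces, *Rev. Mat. Iberoamericana* 18 (2002).
3. J. Batson, D. A. Spielman and N. Srivastava, Twice-Ramanujan sparsifiers, *SIAM J. Comput.* 41 (2012).
4. Yu. Brudnyi and P. Shvartsman, The Whitney problem of existence of a linear extension operator, *J. Geom. Anal.* 7 (1997).
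5. J. Carruth and A. Israel, The Sobolev extension problem on trees and in the plane, arXiv preprint.
6. M. Drake, C. Fefferman, K. Ren and A. Skorobogatova, Sobolev extension in a simple case, arXiv preprint.
7. D. Durfee, R. Kyng, J. Peebles, A. B. Rao and S. Sachdeva, Sampling random spanning trees faster than matrix multiplication, arXiv:1611.07451.
8. C. Fefferman, A. Israel and G. K. Luli, Sobolev extension by linear operators, *J. Amer. Math. Soc.* 27 (2014).
9. C. Fefferman and B. Klartag, Linear extension operators for Sobolev spaces on radially symmetric binary trees, *Adv. Nonlinear Stud.* 23 (2023).
10. L. I. Hedberg and T. H. Wolff, Thin sets in nonlinear potential theory, *Ann. Inst. Fourier* 33 (1983).
11. A. Israel, A bounded linear extension operator for $L^{2,p}(\mathbb R^2)$, *Ann. of Math.* 178 (2013).
12. A. Jonsson and H. Wallin, *Function Spaces on Subsets of $\mathbb R^n$*, Harwood, 1984.
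13. P. Shvartsman, On Lipschitz selections of affine-set valued mappings, *Geom. Funct. Anal.* 11 (2001).
14. P. Shvartsman, On the sum of a Sobolev space and a weighted $L_p$-space, *Adv. Math.* 248 (2013).
15. P. Shvartsman, Sobolev $L^2_p$-functions on closed subsets of $\mathbb R^2$, *Adv. Math.* 252 (2014).
16. A. I. Tyulenev, Almost sharp descriptions of traces of Sobolev $W^1_p(\mathbb R^n)$-spaces to arbitrary compact subsets of $\mathbb R^n$. The case $p\in(1,n]$, arXiv preprint.
17. S. K. Vodop'yanov and A. I. Tyulenev, Sobolev $W^1_p$-spaces on $d$-thick closed subsets of $\mathbb R^n$, *Sb. Math.* 211 (2020).
18. H. Whitney, Analytic extensions of differentiable functions defined in closed sets, *Trans. Amer. Math. Soc.* 36 (1934).
19. J. Xu, The auxiliary space method and optimal multigrid preconditioning techniques for unstructured grids, *Computing* 56 (1996).
20. S. Zhang and J. Xu, Optimal solvers for fourth-order PDEs discretized on unstructured grids, arXiv:1203.0632.
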